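# A worldline quantum energy inequality for the $P(\phi)_2$ models

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a state-independent lower bound on the energy density of every $P(\phi)_2$ model, averaged along any smooth timelike curve against the square of any real test function. There is no restriction on the coupling. For short sampling times $\tau$ the bound has the Ford–Roman form $-C/\tau^2$.

## 1. Introduction

A quantum energy inequality (QEI) is a state-independent lower bound on $\int g(\tau)^2\langle T_{ab}\rangle\dot\gamma^a\dot\gamma^b\,d\tau$ along a timelike curve $\gamma$. QEIs are known for free fields [1–4] and for two-dimensional conformal theories [5]. Their validity under self-interaction is a long-standing problem. The best previous results that I know are these.

- QEIs hold for the massive Ising model [6] and for integrable models with constant scattering function [7]. For general scattering functions they are known on one-particle states [7, 8].
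- Fröb and Cadamuro [9] treat the sine-Gordon model with $\beta^2<4\pi$, for a class of quasi-free states. Their constant depends on an adiabatic cutoff.
- The model-independent results [10, 11] are weaker than a QEI. The bounds derived from the quantum null energy condition in [12] concern null averages.

The $P(\phi)_2$ models, which allow particle production, are proposed as an open case in [13]. We settle this case.

### The result

Let $\phi,\pi$ be the time-zero Fock fields of mass $m>0$ on the line. Let $P$ be a real polynomial of even degree $n\ge4$ with leading coefficient $\lambda>0$, and put $V(y)=P(y)+\frac12m^2y^2$. Let $\gamma$ be a smooth timelike curve, parametrized by proper time on a compact interval. Set
$$H=H_0+\int\chi(x)\,{:}P(\phi(x)){:}\,dx ,$$
where $0\le\chi\in C_c^\infty$ equals $1$ within distance $2$ of the spatial projection of $\gamma$. This Hamiltonian generates the exact $P(\phi)_2$ dynamics in the causal diamond over any interval on which $\chi=1$ [14, 15].

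Put $D_\pm=(\pi\pm\phi')/\sqrt2$ and $K_\pm=\frac12{:}D_\pm^2{:}$. The stress tensor is
$$T_{00}=K_++K_-+{:}V{:},\qquad T_{01}=K_+-K_-,\qquad T_{11}=K_++K_--{:}V{:}-\tfrac1{4\pi}{:}P''{:}.$$
Expectations at time $t$ are taken in $\psi_t=e^{-itH}\psi$. Lemma 1 shows that $\langle T_{ab}\rangle$ is conserved and continuous near $\gamma$.

**Theorem.** There is a constant $C=C(P,m,\gamma)$ such that, for every $\chi$ as above, every unit vector $\psi\in C^\infty(H)$, and every real $g\in C_c^\infty$ supported in the parameter interval,
$$\int g(\tau)^2\,\langle T_{ab}(\gamma(\tau))\rangle\,\dot\gamma^a\dot\gamma^b\,d\tau\ \ge\ -C\,\big|\{g\neq0\}\big|\,\Big(\|g\|_\infty^2+\|g'\|_\infty^2+\|gg''\|_\infty\Big).$$

For the functions $\tau_0^{-1/2}g(\cdot/\tau_0)$ with $\tau_0\to0$, the bound is $-C_g\tau_0^{-2}$. This is the same power as for the massless free field. We do not determine the best constant.

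The constant is independent of $\chi$ and invariant under translations of $\gamma$. Averaging over translates shows that the inequality passes to any continuous distributional limit of these expectation values, in particular to infinite-volume limits. Subtracting a vacuum energy density only changes $C$.

### The method

Fewster and Verch [4] treated the Dirac field, whose energy density is not a sum of squares. They used the square root of the weight to split off a positive frequency integral. They estimated the indefinite remainder by Cauchy–Schwarz, pairing a rapidly decaying factor with a slowly growing one. The Pauli principle makes the growing factor independent of the state.

One of our estimates has a similar form, with truncation at each length scale in place of the Pauli principle. Frequency splitting supplies the decaying factor (Section 3), and truncation supplies the slowly growing one (Section 4).

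Two further steps are needed. A multiplier of Morawetz type [16] converts the worldline average into a spacetime average, in which the potential has the wrong sign. A virial inequality repairs that sign (Section 5). The usual virial $\int b\,\phi\pi$ is too singular, so we apply it only to the part of each wavelet coefficient that exceeds the vacuum fluctuations. This thresholding is borrowed from signal denoising [17]. The scale-by-scale argument of Section 4 is in the spirit of Nelson [18] and of Barashkov and Gubinelli [19].

## 2. The stress tensor

Let $N$ be the number operator and $\mathcal D=\bigcap_jD(H_0N^j)$. We use Rosen's higher-order estimates [15, 20]: for each $j$ there are $j'$ and $c$ such that $H_0N^j(H+c)^{-j'}$ is bounded. Thus $t\mapsto\psi_t$ is smooth with values in $\mathcal D$. These estimates only justify computations. Their constants do not enter the bound.

A Wick monomial of degree $l$ with square-integrable kernel is bounded relative to $(N+1)^{l/2}$. In particular,
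$$\|{:}\phi^l{:}(f)\psi\|\le C_\psi\|f\|_2\qquad(\psi\in\mathcal D).\tag{1}$$
This holds uniformly when $\phi$ is mollified, and the mollified vectors converge.

Put $\omega(k)=\sqrt{k^2+m^2}$. The pair-creation kernel of $K_\pm(f)$ is a multiple of $\hat f(k+k')(\omega\mp k)(\omega'\mp k')/\sqrt{\omega\omega'}$, which is square integrable. Its number-conserving part is the second quantization of a first-order operator. So $K_\pm(f)$ maps $\mathcal D$ continuously into Fock space, with a bound involving finitely many derivatives of $f$.

For $0<\epsilon<\frac12$ we have $\omega^{-1/2-\epsilon}\in L^2$ and $d\Gamma(\omega^{2\epsilon})\le H_0^{2\epsilon}N^{1-2\epsilon}$. Hence ${:}\phi(x)^l{:}$ is a continuous form on $\mathcal D$. It depends continuously on $x$ and is the locally uniform limit of its mollified versions.

**Lemma 1.** In the interior of $\{\chi=1\}$, the expectations $\langle T_{ab}\rangle$ and $k_\pm=\langle K_\pm\rangle$ are continuous, and
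$$\partial_t\langle T_{00}\rangle=\partial_x\langle T_{01}\rangle,\qquad \partial_t\langle T_{01}\rangle=\partial_x\langle T_{11}\rangle .$$

*Proof.* By continuity on $\mathcal D$, it suffices to compute the commutators as forms on finite-particle Schwartz vectors. The free parts are conserved. Let $U_\epsilon(f)=\int f\,{:}P(\phi_\epsilon){:}$, where the subscript denotes mollification, and let $\chi=1$ near $\operatorname{supp}f$.

The symmetrized contraction of $\pi$ with $\phi$ vanishes. So $i[H_0,U_\epsilon(f)]$ and $-i[U_\epsilon(\chi),T_{00}^{\rm free}(f)]$ both tend to $\int f\,{:}\pi P'(\phi){:}$. This gives the first law.

Next,
$$i[T_{01}(f),U_\epsilon(\chi)]=\int\chi\,{:}P'(\phi_\epsilon){:}\,(f\phi')_\epsilon .$$
The vacuum covariance is $\mathsf C(x)=K_0(m|x|)/2\pi$, and $\mathsf C'(x)\sim-1/(2\pi x)$ at the origin. The contraction of $\phi_\epsilon(x)$ with $(f\phi')_\epsilon(x)$ is an average of $\frac12(f(y)-f(z))\mathsf C'(y-z)$ over $y,z$ near $x$. It therefore tends to $-f'(x)/4\pi$. The commutator tends to $-\int f'\,{:}P+P''/4\pi{:}$, which gives the second law.

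The expectations are smooth in $t$, with values in distributions of a fixed finite order in $x$. The difference $\langle T_{00}-T_{11}\rangle$ is continuous, as are all its time derivatives. Each use of the two laws therefore gains one $x$-derivative for $\langle T_{00}\rangle$ and $\langle T_{01}\rangle$, until both are continuous. ∎

## 3. Frequency splitting and local annihilators

We work at a fixed time and write $\psi$ for $\psi_t$. The smeared fields $\phi(f)$ commute. We write $\mathbb E$ and $\mathbb P$ for their joint law in $\psi$. For real $g\in C_c^\infty(\mathbb R)$ put
$$\mathcal N_\pm(g)=\frac1{2\pi}\int_0^\infty\|D_\pm(ge^{\pm i\kappa x})\psi\|^2\,d\kappa .$$
The following is the spatial form of the splitting used in [2–4].

**Lemma 2.** $\displaystyle\int g^2k_\pm\,dx=\mathcal N_\pm(g)-\frac1{8\pi}\int\Big(g'^2+\tfrac12m^2g^2\Big)dx.$

*Proof.* For a finite-particle Schwartz vector, $\langle{:}D_\pm(x)D_\pm(y){:}\rangle$ is smooth and symmetric. By Fourier inversion, the left side equals $\mathcal N_\pm(g)$ minus its Fock vacuum value. That value is
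$$\frac1{16\pi^2}\int d\xi\,|\hat g(\xi)|^2\int_\xi^\infty\frac{(\omega-k)^2}{\omega}\,dk=\frac1{32\pi^2}\int|\hat g(\xi)|^2(\omega(\xi)-\xi)^2\,d\xi ,$$
which is the stated constant because $|\hat g|^2$ is even. The identity extends to $\mathcal D$ by continuity. ∎

Let $\Pi_\pm$ be the projections on positive and negative frequencies, and let $\mathcal H=-i(\Pi_+-\Pi_-)$ be the Hilbert transform. For a real combination $D=c_+D_++c_-D_-$, put $\tilde D=c_+D_+-c_-D_-$ and
$$A_D^g(f)=2\sum_\pm c_\pm D_\pm(g\Pi_\pm f)=D(gf)+i\tilde D(g\mathcal Hf).$$
The map $f\mapsto A^g_D(f)\psi$ on $L^2$ is Hilbert–Schmidt, with
$$\|A_D^g\|_{\rm HS}^2=4\sum_\pm c_\pm^2\,\mathcal N_\pm(g).\tag{2}$$
If $f_y(x)$ is the kernel of a bounded operator $\mathsf S$ on $L^2$, then
$$\int\|A^g_D(f_y)\psi\|^2\,dy\le\|\mathsf S\|^2\|A^g_D\|_{\rm HS}^2.\tag{3}$$

Write $A=B+iB'$ with $B,B'$ Hermitian linear fields. For a vector $\psi'\in\mathcal D$ and a real function $F$ of the field $\phi$,
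$$\|B\psi'\|^2\le\|A\psi'\|^2+|[B,B']|\,\|\psi'\|^2,\tag{4}$$
$$\operatorname{Re}\langle F\psi,B\psi\rangle=\operatorname{Re}\langle F\psi,A\psi\rangle-\tfrac i2\langle[F,B']\rangle .\tag{5}$$
Here $F$ may be any smooth function of finitely many smeared fields with bounded first derivatives. By Riemann sums, it may also depend on the integrals $X_s$ defined below.

### Conventions through Section 5

Fix a spacetime point and $0<r\le1$. Take the point as origin and $r$ as the unit of length, and assume $\chi=1$ near $[-4,4]$. In these units the mass is $rm$ and the potential is $r^2V$. Wick powers are unchanged, and $k_\pm$ denotes the rescaled densities.

Fix $g_0\in C_c^\infty(-4,4)$ with $0\le g_0\le1$ and $g_0=1$ on $[-3,3]$. The *local kinetic energy* is
$$\mathcal N=1+\mathcal N_+(g_0)+\mathcal N_-(g_0)=\int g_0^2(k_++k_-)\,dx+O(1).$$

We use a tolerance $\epsilon$, a large integer $J$, and a threshold
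$$0<M\le M_r:=r^{-2/(n-2)}.$$
Constants never depend on $r$, $M$, $\chi$ or $\psi$. Constants written $C_J$ may depend on both $J$ and $\epsilon$.

For real $\theta$ supported in $[-3,3]$, put $A(\theta)=A^{g_0}_{\phi'}(\theta)$ and $\tilde\theta=g_0\mathcal H\theta$. Then (5) and (2) give
$$\mathbb E[F\phi'(\theta)]=\tfrac12\mathbb E[\partial_{\tilde\theta}F]+\operatorname{Re}\langle F\psi,A(\theta)\psi\rangle,\qquad\|A(\theta)\psi\|^2\le2\|\theta\|_2^2\,\mathcal N,\tag{6}$$
where $\partial_{\tilde\theta}$ is the derivative with respect to $\phi$ in the direction $\tilde\theta$.

**Lemma 3.** Let $u=\phi'(\theta)$, with $\|\theta\|_2\|\theta'\|_2$ bounded by a constant. For all $R\ge0$,
$$\mathsf T(R):=\mathbb E[u^2;\,|u|\ge R]\le C\big(\|A(\theta)\psi\|^2+e^{-R}\big).$$

*Proof.* By (4), $\mathsf T(0)\le\|A(\theta)\psi\|^2+C$. For large $R$, take a smooth $0\le\zeta\le1$ with $|\zeta'|\le2$ which vanishes for $|u|\le R-1$ and equals $1$ for $|u|\ge R$. With $F=u\zeta(u)$, (6) gives
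$$\mathbb E[u^2\zeta]\le CR\,\mathbb P(|u|\ge R-1)+\tfrac12\mathbb E[u^2\zeta]+\tfrac12\|A(\theta)\psi\|^2 .$$
Hence $\mathsf T(R)\le\|A(\theta)\psi\|^2+e^{-1}\mathsf T(R-1)$ once $R$ exceeds a constant. Iterate. ∎

Suppose $f_1,f_2$ have equal integrals, are bounded by $C2^j$, and are supported in a common subinterval of $[-3,3]$ of length $C2^{-j}$. The case $R=0$ gives
$$\mathbb E\big(\phi(f_1)-\phi(f_2)\big)^2\le C(2^{-j}\mathcal N+1).\tag{7}$$

### The thresholded field

By [21] there are real $\varphi,e\in C_c^4$ with $\int\varphi=1$, $\int e=0$, $|\hat\varphi|\le1$ and
$$|\hat\varphi(k)|^2+|\hat e(k)|^2=|\hat\varphi(k/2)|^2.$$
Put $e_j=2^je(2^j\cdot)$ for $j\ge J$, and $e_*=2^J\varphi(2^J\cdot)$. The index $*$ precedes all the others, and for $j=*$ the symbol $2^j$ means $2^J$. Define
$$e_{j,y}=e_j(\cdot-y),\qquad u_j(y)=\phi(e_{j,y}),\qquad \hat\rho=|\hat\varphi|^2,\qquad\rho_j=2^j\rho(2^j\cdot).$$
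We take $J$ large enough that all $e_j$ and $\rho_j$ are supported in $[-\frac14,\frac14]$. For integers $S\ge J$,
$$\phi_S(x):=\phi(\rho_S(\cdot-x))=\sum_{j<S}\int e_{j,y}(x)\,u_j(y)\,dy .$$

Set $R_*=M$ and $R_j=2j$ for $j\ge J$. Fix a smooth $0\le\zeta\le1$ which vanishes on $(-\infty,0]$ and equals $1$ on $[1,\infty)$. Define
$$\zeta_j(u)=\zeta(|u|-R_j),\qquad\eta_j(u)=\int_0^u\zeta_j^2,\qquad X_S(x)=\sum_{j<S}\int e_{j,y}(x)\,\eta_j(u_j(y))\,dy .$$
Extend $\rho_s$, $\phi_s$ and $X_s$ to real $s\ge J$ by linear interpolation. Since $|\eta_j(u)-u|\le R_j+1$, we have the *state-independent* bound
$$|X_s-\phi_s|\le Cs^2M_r .\tag{8}$$

For $j\ge J$, the compactly supported primitive of $e_j$ has $L^1$ norm and squared $L^2$ norm $O(2^{-j})$. Put $\mathsf T_j(y)=\mathbb E[u_j(y)^2;\,|u_j(y)|\ge2j]$. Lemma 3, (6) and (3) give
$$\sup_{|y|\le2}\mathsf T_j(y)\le C2^{-j}\mathcal N,\qquad\int_{-2}^2\mathsf T_j(y)\,dy\le C4^{-j}\mathcal N.\tag{9}$$

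## 4. Lower bounds on Wick polynomials

Fix $|x|\le1$ and suppress it from the notation. Put $U(y)=\min(r^2y^n,y^2)$.

**Lemma 4.** Let $Q,R$ be real polynomials of degrees at most $n$ and $n-1$. Suppose their coefficients are bounded by $C_0$, and that their top coefficients satisfy $Q_n+R_{n-1}\ge1/C_0$. Let $c_s$ be the vacuum variance of $\phi_s$, and set
$$G_s(y,\xi)=e^{-c_s\partial_y^2/2}\big(Q(y)+\xi R(y)\big),\qquad \Gamma_s(y)=\big(1+(y/L)^n\big)^{-(n-2)/n},\qquad L=2^{s/(4n)}M_r .$$
For $\epsilon>0$ and $S\ge J\ge J_0(\epsilon,C_0)$,
$$r^2\,\mathbb E\,G_S(\phi_S,X_S)\ge r^2\,\mathbb E\big[G_J(\phi_J,X_J)\Gamma_J(\phi_J)\big]-\epsilon\big(\mathbb E\,U(\phi_J)+\mathcal N\big)-C_J .$$

*Proof.* Put $F=r^2G_s\Gamma_s$. We differentiate $\mathbb EF(s,\phi_s,X_s)$ at non-integer $s$.

*The derivative.* We have $\dot\phi_s=\phi'(\theta_s)$, where $\theta_s$ is bounded and is supported in an interval of length $C2^{-s}$. With $\rho_s$ centred at $x$,
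$$(\rho_s,\tilde\theta_s)=(\rho_s,|k|^{-1}\dot\rho_s),\qquad\dot c_s=(\rho_s,\omega^{-1}\dot\rho_s).$$
The first quantity is at most $\|\rho_s\|_2\|\theta_s\|_2\le C$ in modulus. The two differ by at most
$$\|\rho_s\|_1\|\theta_s\|_1\int(1-|k|/\omega)\,dk\le C2^{-s}.$$
By (6), therefore,
$$\frac d{ds}\mathbb EF=\mathbb E\big[\partial_sF+\tfrac12\dot c_sF_{yy}\big]+O(2^{-s})\,\mathbb EF_{yy}+\tfrac12\mathbb E\big[F_{y\xi}\,\partial_{\tilde\theta_s}X_s\big]+\operatorname{Re}\langle F_y\psi,A(\theta_s)\psi\rangle+\mathbb E\big[F_\xi\dot X_s\big].\tag{10}$$

*The slowly growing factors.* Put $\ell=s+\log(1/r)$. Then $c_s\le C\ell$, $\ell\le CsM_r$ and $r^2\ell^n\le Cs^n$. On the strip (8), for $i\le2$,
$$|\partial_y^iG_s|\le C(|y|+L)(|y|+\ell)^{n-1-i},\qquad|\partial_y^i\partial_\xi G_s|\le C(|y|+\ell)^{n-1-i},$$
$$|\partial_y^i\Gamma_s|\le CL^{n-2}(|y|+L)^{2-n-i}.$$
Since $r^2L^{n-2}\le2^{s/4}$, these imply
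$$|F_{yy}|+|F_{y\xi}|\le C2^{s/4},\qquad|F_y|+|F_\xi|\le C2^{s/4}\big(1+U(y)\big)^{1/2}.\tag{11}$$
For the second bound when $|y|\ge L$, note that $U=y^2$ there. When $|y|\le L$, use $n\ge4$ to get $L(|y|+\ell)^{n-2}\le CL^{n/2-1}(|y|+\ell)^{n/2}$, and then use $r^2y^n\le r^2L^{n-2}U(y)$.

Also $U(y+y')\le C(U(y)+y'^2)$, and $\mathbb E\dot\phi_s^2\le C\mathcal N$ by (7). Thus
$$1+\mathbb E\,U(\phi_s)\le Cs^2Y,\qquad Y:=\mathbb E\,U(\phi_J)+\mathcal N .$$

*The decaying factors.* By (6) and (9),
$$\|A(\theta_s)\psi\|^2+\mathbb E\dot X_s^2\le C2^{-s}\mathcal N .$$
We have $|(e_{j,y},\tilde\theta_s)|\le C2^{(j-s)/2}$, and $\mathbb E\eta_j'(u_j(y))\le C2^{-j}\mathcal N$ for $j\ne*$. Hence
$$\mathbb E|\partial_{\tilde\theta_s}X_s|\le C2^{-s/2}(2^{J/2}+\mathcal N).$$
So the last four terms of (10) are bounded in modulus by $Cs2^{-s/4}(Y+2^{J/2})$.

*The first term.* Since $\partial_sG_s+\frac12\dot c_s\partial_y^2G_s=0$,
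$$\partial_sF+\tfrac12\dot c_sF_{yy}=r^2\Big(G_s\,\partial_s\Gamma_s+\dot c_s\,\partial_yG_s\,\Gamma_s'+\tfrac12\dot c_s\,G_s\Gamma_s''\Big).$$
Here $\partial_s\Gamma_s=\frac{\log2}{4n}|y\Gamma_s'|$ and $|y\Gamma_s''|\le C|\Gamma_s'|$.

Suppose $|y|\ge C_1s^2M_r$, with $C_1$ large. Then (8) gives $G_s\ge y^n/(2C_0)$ and $|\partial_yG_s|\le C|y|^{n-1}$. So the expression is nonnegative.

For smaller $|y|$, both $G_s$ and $\partial_yG_s$ are $O((s^2M_r)^n)$. The quantities $\partial_s\Gamma_s$, $\Gamma_s'$, $\Gamma_s''$ and $1-\Gamma_s$ are $O((1+y^n)L^{-n})$. So the expression is at least $-Cs^{4n}2^{-s/4}(1+U(y))$.

The same two cases give this lower bound for $r^2G_s(1-\Gamma_s)$ as well.

Altogether,
$$\frac d{ds}\mathbb EF\ge-Cs^{4n+2}2^{-s/4}(Y+2^{J/2}).$$
Integrate from $J$ to $S$, remove the factor $\Gamma_S$, and take $J$ large. ∎

Define
$$\Psi_M(y)=(|y|-M)_+,\qquad Z_M(y)=\min(|y|,5M)^n .$$
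We will use the elementary inequalities
$$\begin{aligned}|\Psi_M(y)^2-\Psi_M(y')^2|&\le\epsilon\,\Psi_M(y')^2+C_\epsilon(y-y')^2,\\ Z_M(y)&\le(1+\epsilon)Z_M(y')+C_\epsilon M^{n-2}(y-y')^2.\end{aligned}\tag{12}$$

**Corollary 5.** For small $\epsilon$ and $S\ge J\ge J_0(\epsilon,C_0)$, the following hold.

(a) If $Q$ has degree $n$, coefficients bounded by $C_0$, and $Q_n\ge1/C_0$, then
$$r^2\langle{:}Q(\phi(x)){:}\rangle\ge(Q_n-\epsilon)\,\mathbb E\min\big(r^2\phi_J^n,\ \epsilon^{-1}\phi_J^2\big)-\epsilon\mathcal N-C_J .$$

(b) We have
$$r^2\,\mathbb E\big[X_S\,{:}V'(\phi_S){:}-3\lambda\,{:}\phi_S^n{:}\big]\ge-\tfrac{13}4\lambda r^2\,\mathbb EZ_M(\phi_J)-\epsilon\big(\mathbb E\Psi_M(\phi_J)^2+\mathcal N\big)-C_J .$$

*Proof.* Apply Lemma 4 with a much smaller tolerance $\epsilon'$.

(a) Take $R=0$ and let $S\to\infty$. Young's inequality gives $G_J\ge(Q_n-\epsilon')y^n-C_{\epsilon'}\ell^n$, and $r^2\ell^n\le C_J$. For large $J$,
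$$r^2y^n\Gamma_J\ge(1-\epsilon')\min(r^2y^n,y^2/\epsilon).$$
This minimum also dominates $U$, which proves (a).

(b) Take $Q=-3\lambda y^n$ and $R=V'$. By (7), $X_J$ differs from $\operatorname{sgn}(\phi_J)\Psi_M(\phi_J)$ by a variable with second moment at most $C(2^{-J}\mathcal N+1)$. By (11), making this replacement in $F$ costs at most $\epsilon'Y+C_J$.

After the replacement, Young's inequality gives
$$G_J\ge\lambda\big(n\Psi_M(y)|y|^{n-1}-\tfrac{25}8y^n\big)-C\ell^n\ge-\tfrac{25}8\lambda Z_M(y)-C\ell^n .$$
The last step uses $n\Psi_M(y)\ge\frac{16}5|y|$ for $|y|\ge5M$. Finally, $U\le r^2Z_M+4\Psi_M^2$. ∎

## 5. A local virial inequality

Given smooth real functions $\alpha(t)$ and $a(t,x)$, put
$$k^\alpha=e^{2\alpha}k_++e^{-2\alpha}k_-,\qquad\nu=(\sinh\alpha,\cosh\alpha),$$
$$\mathcal Lb=\tfrac12(\partial_t^2-\partial_x^2)b+2\operatorname{div}(ab\nu)-2a^2b .$$
Let $\Phi(t,x)$ be the field at time $t$ smeared with $l^{-1}\rho((\cdot-x)/l)$, where $l=l(t,x)\in[2^{-J-1},2^{-J+1}]$ is continuous.

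**Proposition 6.** Let $b=\beta^2$ with $\beta\in C_c^\infty((-1,1)^2)$ real. Suppose $\|\beta\|_{C^2}$, $\|a\|_{C^1}$ and $\|\alpha\|_{C^1}$ are at most $C_0$ on this square. For $J\ge J_0(\epsilon,C_0)$,
$$\begin{aligned}\iint b\big(2k^\alpha-3\lambda r^2\langle{:}\phi^n{:}\rangle\big)\ \ge\ &\iint(\mathcal Lb)\,\mathbb E\Psi_M(\Phi)^2-\tfrac{10}3\lambda r^2\iint b\,\mathbb EZ_M(\Phi)\\&-\epsilon\int_{-1}^1\Big(\mathcal N+\int_{-2}^2\mathbb E\Psi_M(\Phi)^2\,dx\Big)dt-C_J .\end{aligned}$$

*Proof.* The functions $\zeta_j,\eta_j$ are evaluated at $u_j(y)$. Integrals in $y$ run over $[-2,2]$ unless stated otherwise. For multipliers $f,f'$, which may depend on $y$, put
$$\mathsf B_j(D;f,f')=\int\operatorname{Re}\big\langle\zeta_jD(fe_{j,y})\psi,\ \zeta_jD(f'e_{j,y})\psi\big\rangle\,dy .$$

*Step 1: an exact identity.* The operators $\eta_j$ and $\pi(be_{j,y})$ preserve $\mathcal D$. For $\eta_j$ this follows by Fourier expansion in Weyl operators. On $\mathcal D$,
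$$i[H,\eta_j]=\eta_j'\,\pi(e_{j,y})-\tfrac i2\|e_j\|_2^2\,\eta_j'',\qquad i[H,\pi(f)]=\phi(\partial_x^2f)-r^2\,{:}V'{:}(f).$$
Differentiate $\operatorname{Re}\langle\eta_j\psi_t,\pi(be_{j,y})\psi_t\rangle$ in $t$, and integrate over $t$ and $y$. Integrate by parts in $y$, using
$$\phi\big(\partial_x^2(be_{j,y})\big)=\partial_y\phi'(be_{j,y})-\phi'(b_xe_{j,y}),\qquad\partial_yu_j=\phi'(e_{j,y}).$$
The result is
$$r^2\iint\mathbb E\big[\eta_j\,{:}V'{:}(be_{j,y})\big]\,dy\,dt=\int\big[\mathsf B_j(\pi;1,b)-\mathsf B_j(\phi';1,b)+\mathsf F_j+\mathsf R_j\big]\,dt,\tag{13}$$
where
$$\mathsf F_j=\int\operatorname{Re}\big\langle\eta_j\psi,\big(\pi(b_te_{j,y})-\phi'(b_xe_{j,y})\big)\psi\big\rangle\,dy,$$
$$\mathsf R_j=-\tfrac14\|e_j\|_2^2\int(e_{j,y},be_{j,y})\,\mathbb E\eta_j'''\,dy .$$
By bilinearity, we may replace $(\pi,\phi')$ in the two $\mathsf B_j$ terms by
$$D_0=\cosh\alpha\;\pi+\sinh\alpha\;\phi',\qquad D_1=\tilde D_0=\sinh\alpha\;\pi+\cosh\alpha\;\phi'.$$

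*Step 2: basic estimates.* Put $\mathsf p_j=4^j\int\mathbb P(|u_j(y)|\ge R_j)\,dy$. By (9), $\mathsf p_j\le C\mathcal N/j^2$ for $j\ne*$. Trivially $\mathsf p_*\le C_J$. Also $|\mathsf R_j|\le C\mathsf p_j$.

Call a multiplier $f$ *admissible* if $|f|\le C$ and $|\partial_xf|\le C2^j$ on $\operatorname{supp}e_{j,y}$. For such $f$, write $A=A_D^g(fe_{j,y})=B+iB'$, with $g=\beta$ or $g=g_0$. Then $|[B,B']|\le C4^j$, and the commutators of $B$ and $B'$ with $u_j(y)$ are $O(2^j)$. Apply (4) to $\zeta_j\psi$, and commute $\zeta_j$ through $B$ and $A$. This gives
$$\mathsf B_j(D;gf,gf)^{1/2}\le\Big(\int\|A_D^g(fe_{j,y})\psi\|^2\,dy\Big)^{1/2}+C\mathsf p_j^{1/2}.\tag{14}$$
With $g=g_0$, (3) yields $\mathsf B_j(D;f,f)\le C(\mathcal N+\mathsf p_j)$. Similarly, (5) and (3) give, for smooth Lipschitz $F$,
$$\int\big|\operatorname{Re}\langle F(u_j)\psi,D(fe_{j,y})\psi\rangle\big|\,dy\le C\Big(\mathcal N\int\mathbb EF(u_j)^2\,dy\Big)^{1/2}+C2^j\int\mathbb E|F'(u_j)|\,dy.\tag{15}$$
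Together with (9), this gives $|\mathsf F_j|\le C2^{-j}\mathcal N$ for $j\ne*$.

Put $\Delta=\beta-\beta(t,y)$. The multiplier $2^j\Delta$ is admissible, so
$$\mathsf B_j(D;1,b)-\mathsf B_j(D;\beta,\beta)=\mathsf B_j(D;1,\beta\Delta)-\mathsf B_j(D;\Delta,\beta)=O\big(2^{-j}(\mathcal N+\mathsf p_j)\big).$$

*Step 3: the kinetic terms.* Let $\mathsf a_j=\int_{\mathbb R}\|A^\beta_{D_0}(e_{j,y})\psi\|^2\,dy$. Since $\sum_j|\hat e_j|^2=1$, (2) and Lemma 2 give
$$\sum_j\mathsf a_j=2\int bk^\alpha\,dx+O(1)\le C\mathcal N .$$
The last bound follows from Lemma 2 applied to $g_0\sqrt{C-b}$. By (14) with $g=\beta$ and $f=1$,
$$\sum_{j\ne*}\mathsf B_j(D_0;\beta,\beta)\le\sum_{j\ne*}\mathsf a_j+CJ^{-1/2}\mathcal N .$$
For $j\ne*$ we discard the nonpositive term $-\mathsf B_j(D_1;\beta,\beta)$.

For $j=*$, expand $A^*A=B^2+B'^2+i[B,B']$. The operator $\mathcal H$ is unitary and commutes with convolution by $e_*$. Invariance of the Hilbert–Schmidt norm therefore gives
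$$\int_{\mathbb R}\|D_1(\beta\mathcal He_{*,y})\psi\|^2\,dy=\int_{\mathbb R}\|D_1(\beta e_{*,y})\psi\|^2\,dy .$$
Hence $\mathsf B_*(D_0;\beta,\beta)+\mathsf B_*(D_1;\beta,\beta)\le\mathsf a_*+C_J$. The sum over $j<S$ of the right sides of (13) is thus at most
$$2\iint bk^\alpha+\int\big[\mathsf F_*-2\mathsf B_*(D_1;\beta,\beta)\big]\,dt+CJ^{-1/2}\int_{-1}^1\mathcal N\,dt+C_J.\tag{16}$$

*Step 4: the lowest mode.* Evaluate $a\beta$ at $(t,y)$ and complete the square:
$$-2\|\zeta_*D_1(\beta e_{*,y})\psi\|^2\le4a\beta\operatorname{Re}\langle\zeta_*\eta_*\psi,D_1(\beta e_{*,y})\psi\rangle+2a^2b\,\mathbb E\Psi_M(u_*)^2 .$$
Here and in $\mathsf F_*$, replace the multipliers $\beta,b_t,b_x$ inside the fields by their values at $(t,y)$. By (15), the error is at most
$$C2^{-J}\Big(\mathcal N+\int\mathbb E\Psi_M(u_*)^2\,dy\Big)+C_J.$$

Let $F$ be $\eta_*$ or $\zeta_*\eta_*$, and put $\mathsf f(u)=\int_0^uF$. Then $|\mathsf f-\frac12\Psi_M^2|\le\Psi_M$, and
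$$\operatorname{Re}\langle F\psi,\pi(e_{*,y})\psi\rangle=\partial_t\mathbb E\mathsf f(u_*),\qquad\mathbb E\big[F\phi'(e_{*,y})\big]=\partial_y\mathbb E\mathsf f(u_*).$$
Integrate by parts in $t$ and $y$. Up to errors of the form allowed in the statement, the second term of (16) is at most $-\iint(\mathcal Lb)\,\mathbb E\Psi_M(u_*)^2$.

*Step 5: the potential.* In the sum over $j<S$ of the left sides of (13), replace ${:}V'(\phi){:}$ by ${:}V'(\phi_S){:}$. For fixed $\psi$, the error in each term tends to zero as $S\to\infty$. By (1) and (9), it is at most $C_\psi2^{-j/2}$, uniformly in $S$. So the total error tends to zero.

The resulting sum is $r^2\iint b\,\mathbb E[X_S\,{:}V'(\phi_S){:}]$. Apply Corollary 5(b) and let $S\to\infty$.

Finally, replace $u_*$ and $\phi_J$ by $\Phi$, using (7), (12) and $r^2M^{n-2}\le1$. Choosing the intermediate tolerances small, and then $J$ large, proves the proposition. ∎

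## 6. Proof of the theorem

Return to the original units. Write the curve as $x=x_\gamma(t)$, with velocity $v=\tanh\alpha$, and let $T_\gamma(t)$ be the energy density along it. Absorb $(d\tau/dt)^{1/2}$ into $g$. By homogeneity, it suffices to prove
$$\int g^2\,T_\gamma\,dt\ge-C|I|,\qquad I=\{g\ne0\},\qquad\text{when }|g|,\ |\dot g|,\ |g\ddot g|\le1 .$$

We choose parameters in the order $p,\mu,\delta,l_0,\epsilon,J$. The numbers $p,l_0,J$ are large and the others are small. In this section:

- $C$ depends only on $P,m,\gamma$.
- $C_p$ and $O(\cdot)$ may also depend on $p$.
- $X\succeq Y$ means $X\ge Y-C'|I|$, where $C'$ may depend on all the parameters, but not on $\psi$, $\chi$ or $g$.

### Step 1: from the curve to a tube

Let $[\sigma]$ be $|\sigma|$ convolved with a nonnegative even mollifier of radius $p^{-2}$. On $(-1,1)$ let $W(\sigma)$ be the multiple of $(1-[\sigma])^p$ with integral one, extended by zero. For Hilbert-space-valued $u$ with $u(0)=0$,
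$$\int\frac{W\|u\|^2}{(1-|\sigma|)^2}\le\frac C{p^2}\int W\|u'\|^2,\qquad\int W\,|(\log W)''|\,\|u\|^2\le\frac Cp\int W\|u'\|^2.\tag{17}$$
The first is Hardy's inequality for the weight $(1-|\sigma|)^p$, whose constant is $4/(p-1)^2$. The second follows from the first, from Poincaré's inequality on $|\sigma|\le p^{-2}$, and from
$$|(\log W)''|\le Cp(1-|\sigma|)^{-2}+Cp^3\,1_{|\sigma|\le p^{-2}}.$$

For $t\in I$ put
$$h=\delta|g|,\qquad\sigma=\frac{x-x_\gamma}h,\qquad w=hW(\sigma),\qquad d=h(1-|\sigma|).$$
We work on the tube $\Omega=\{t\in I,\ |\sigma|<1\}$. Note that $\iint_\Omega w\,d^{-2}\le C_p|I|$.

Set $\mathsf t_\pm=k_\pm-\langle{:}P''{:}\rangle/16\pi$ and $\vartheta=\frac14\langle{:}2V+P''/4\pi{:}\rangle$. By Lemma 1,
$$(\partial_x\mp\partial_t)\mathsf t_\pm=(\partial_x\pm\partial_t)\vartheta,\qquad T_\gamma=e^{2\alpha}\mathsf t_++e^{-2\alpha}\mathsf t_-+2\vartheta .$$
Let $\Theta$ be supported in $[-1,1]$, with a unit jump at $0$ and $\Theta'=-W$ elsewhere. Then $|\Theta|\le W$. Test the two conservation laws against
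$$\xi_\pm=(B_\pm+\sigma E_\pm)\Theta(\sigma),\qquad B_\pm=\frac{e^{\pm2\alpha}h^2}{1\pm v},\qquad E_\pm=\pm\frac{h\dot B_\pm}{1\pm v}.$$
Extended by zero, these functions are Lipschitz on each side of the curve. Writing $\delta_\gamma$ for the Dirac measure at $x=x_\gamma(t)$, we find
$$(\partial_x\mp\partial_t)\xi_\pm=e^{\pm2\alpha}h^2\delta_\gamma-w_\pm,\qquad(\partial_x\pm\partial_t)\xi_\pm=h^2\delta_\gamma-(1+O(\delta))w,$$
where
$$w_\pm=h^{-1}(1\pm v\pm\sigma\dot h)(B_\pm+\sigma E_\pm)W\pm\big(\dot E_\pm-\dot hE_\pm/h\big)\sigma\Theta .$$
The choice of $E_\pm$ makes $w_\pm$ continuous across the curve. Moreover,
$$w_\pm=(e^{\pm2\alpha}+O(\delta))w,\qquad|\partial_xw_\pm|\le C_pw/d.$$
We obtain the identity
$$\begin{aligned}\int h^2T_\gamma\,dt={}&\int4h^2\vartheta|_\gamma\,dt+\tfrac25\iint w\big(2k^\alpha-3\lambda\langle{:}\phi^n{:}\rangle\big)\\&+\sum_\pm\iint\big(w_\pm-\tfrac45e^{\pm2\alpha}w\big)k_\pm+\iint w\,\langle{:}Q_{t,x}(\phi){:}\rangle.\end{aligned}\tag{18}$$
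The polynomials $Q_{t,x}$ have uniformly bounded coefficients and leading coefficient $(\frac15+O(\delta))\lambda$.

### Step 2: controlling the local energies

Suppose a weight $f$ is Lipschitz in $x$, is comparable to $w$, and has $|\partial_xf|$ bounded by a constant times $w/d$. Since $k_\pm$ is continuous, the lower bound in Lemma 2 extends by mollification to $\sqrt f$. Thus
$$\iint fk_\pm\succeq0.\tag{19}$$
In particular, $\mathcal K:=\iint w(k_++k_-)\succeq0$.

Put $r=d/p^2$. Choose a Whitney partition $\sum_i\chi_i^2=1$ on $\Omega$. Here $\chi_i$ is supported in the square with centre $z_i=(t_i,x_i)$ and half-side $r_i=r(z_i)$, and its derivatives of order $k$ are at most $C_kr_i^{-k}$. The squares enlarged fourfold lie in $\Omega$ and have bounded overlap. On each of them $r/r_i\in[\frac12,2]$, and $w$ is comparable to $w(z_i)$. These constants are independent of $p$, because $|\nabla\log w|\le Cp/d$. Also $\sum_iw(z_i)\le C_p|I|$.

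Let $\mathcal N_i(t)$ be the local kinetic energy with centre $x_i$ and scale $r_i$. Let $\mathcal N_\gamma(t)$ be the one with centre $x_\gamma(t)$ and scale $h/p^2$. Define $\Phi$ on $\Omega$ with smoothing length $l=2^{-J}r$, and let $\Phi_\gamma$ be its value on the curve. Put
$$\mathcal E=\sum_i\frac{w(z_i)}{r_i}\int_{|t-t_i|<r_i}\mathcal N_i\,dt,\qquad\mathcal G=\iint w\,\mathbb E(\partial_x\Phi)^2=\int_I\int W\,\mathbb E(\partial_\sigma\Phi)^2\,d\sigma\,dt .$$
We claim that
$$\mathcal E\preceq C\mathcal K,\qquad\int_I\mathcal N_\gamma\,dt\preceq C_p\mathcal K,\qquad\mathcal G\preceq C\mathcal K.\tag{20}$$

Up to $O(|I|)$, we have $\mathcal E=\iint f(k_++k_-)$ with $0\le f\le Cw$ and $|\partial_xf|\le C_pw/d$. Applying (19) to $2Cw-f$ gives the first claim. The second is proved in the same way.

For the third, use the units of the $i$-th square. There $\partial_x\Phi=\phi'(\theta_x)$, where
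$$\theta_x(x')=l^{-1}(1+z\,\partial_xl)\rho(z),\qquad z=(x'-x)/l .$$
By Schur's test, this kernel defines an operator of norm at most $C$. So (3) and (4) give $\int_{-1}^1\mathbb E(\partial_x\Phi)^2\,dx\le C\mathcal N_i+C_J$. Summing over $i$ gives $\mathcal G\preceq C\mathcal E$.

### Step 3: summing the virial inequalities

Choose
$$M(t)=\mu\,h^{-2/(n-2)},\qquad a=\frac{(\log W)'(\sigma)}{2h\cosh\alpha}.$$
We have $\partial_x\sigma=1/h$, $\partial_t\sigma=-(v+\sigma\dot h)/h$ and $1-v^2=\cosh^{-2}\alpha$. Direct differentiation gives
$$\mathcal Lw=\frac{W(\log W)''}{2h\cosh^2\alpha}+O(\delta)\,w\,d^{-2}.\tag{21}$$
Define
$$\mathcal B=\int_I\mathbb E\Psi_{M/2}(\Phi_\gamma)^2\,dt,\qquad\mathcal W=\lambda\int_Ih^2\,\mathbb E\min\big(\Phi_\gamma^n,\ \epsilon^{-1}h^{-2}\Phi_\gamma^2\big)\,dt .$$
Both are finite. Indeed, $\Psi_{M/2}(y)^2\le4y^4/M^2$, and for fixed $\psi$ the moments of $\Phi_\gamma$ grow at most like powers of $\log(1/h)$.

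Apply (17) to $u=\Phi-\Phi_\gamma$. Using also (12), we get
$$\begin{aligned}\iint h^{-1}W|(\log W)''|\,\mathbb E\Psi_M(\Phi)^2&\le Cp^{-1}\mathcal G+C_p\mathcal B,\\ \iint w\,d^{-2}\,\mathbb E\Psi_{M/2}(\Phi)^2&\le C_p(\mathcal G+\mathcal B),\\ \lambda\iint w\,\mathbb EZ_M(\Phi)&\le\tfrac{11}{10}\mathcal W+C\mu\,\mathcal G .\end{aligned}\tag{22}$$
The last line uses $h^2M^{n-2}\le\mu$ and $\epsilon\le5^{2-n}$.

Apply Proposition 6 in the $i$-th square, with $b=\chi_i^2w/w(z_i)$ and threshold $M(t_i)$. In the units of that square $a$ becomes $r_ia$, and the hypotheses hold with $C_0=C_p$.

On the enlarged square, $M(t_i)=(1+O(\delta))M(t)$. Replacing $M(t_i)$ by $M(t)$ therefore changes $\Psi_M^2$ by $O(\delta)\Psi_{M/2}^2$, and changes $Z_M$ by a factor $1+O(\delta)$.

Multiply by $w(z_i)$ and sum over $i$. The sums converge absolutely by (20) and (22). Since $\mathcal L$ is linear, the terms $w(z_i)\mathcal Lb$ add up to $\mathcal Lw$. From (20)–(22) we obtain
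$$\iint w\big(2k^\alpha-3\lambda\langle{:}\phi^n{:}\rangle\big)\succeq-\tfrac{15}4\mathcal W-C_p\mathcal B-\big(Cp^{-1}+C\mu+C_p\delta+C_p\epsilon\big)\mathcal K.\tag{23}$$

### Step 4: one tube

We bound the other three terms of (18).

- By Corollary 5(a) on the curve and (20), the first term is $\succeq\frac74\mathcal W-C_p\epsilon\mathcal K$.
- By (19), the kinetic sum is $\succeq c\,\mathcal K$ for small $\delta$, where $c=\frac1{10}\min e^{-2|\alpha|}$.
- By Corollary 5(a) in each square and (20), the last term is $\succeq-C\epsilon\mathcal K$.

Insert these bounds and (23) into (18). Fix $p$ large and then $\mu$ small. For all sufficiently small $\delta$ and $\epsilon$, the total coefficient of $\mathcal K$ is positive. Hence, for all sufficiently large $J$,
$$\int h^2T_\gamma\,dt\succeq\tfrac14\mathcal W-C_p\mathcal B.\tag{24}$$

### Step 5: averaging over the width of the tube

Fix an admissible $\delta$ and put $h_i=2^{-i}\delta|g|$. For $i=1,\dots,l_0$, apply (24) with $(\delta,J)$ replaced by $(2^{-i}\delta,J-i)$. The smoothing length on the curve is $2^{-J}h_0/p^2$ for every $i$. So $\Phi_\gamma$ is the same random variable in all $l_0$ inequalities.

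Write $M_i=\mu h_i^{-2/(n-2)}$. Divide the $i$-th inequality by $(2^{-i}\delta)^2$ and average over $i$:
$$\int g^2T_\gamma\,dt\succeq\int_Ig^2\,\mathbb E\Big[\frac\lambda4\min\big(\Phi_\gamma^n,\ \epsilon^{-1}h_0^{-2}\Phi_\gamma^2\big)-\frac{C_p}{l_0}\sum_{i=1}^{l_0}h_i^{-2}\,\Psi_{M_i/2}(\Phi_\gamma)^2\Big]dt .$$

For a real number $y$, the term $\Psi_{M_i/2}(y)$ vanishes unless $h_i^{-2}<(2|y|/\mu)^{n-2}$. The numbers $h_i^{-2}$ form a geometric sequence, so
$$\frac1{l_0}\sum_{i=1}^{l_0}h_i^{-2}\,\Psi_{M_i/2}(y)^2\le\min\Big(\frac{C\mu^{2-n}}{l_0}\,y^n,\ \ 4^{l_0}h_0^{-2}y^2\Big).$$
Choose $l_0$ large and then $\epsilon$ small. The expression in square brackets is then nonnegative for every value of $\Phi_\gamma$. Finally choose $J$ large enough for all $l_0$ applications of (24).

This proves $\int g^2T_\gamma\,dt\ge-C|I|$, with $C$ depending only on $P$, $m$ and $\gamma$. ∎

## References

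1. L. H. Ford, T. A. Roman, *Averaged energy conditions and quantum inequalities*, Phys. Rev. D 51 (1995) 4277.
2. C. J. Fewster, S. P. Eveson, *Bounds on negative energy densities in flat spacetime*, arXiv:gr-qc/9805024.
3. C. J. Fewster, *A general worldline quantum inequality*, arXiv:gr-qc/9910060.
4. C. J. Fewster, R. Verch, *A quantum weak energy inequality for Dirac fields in curved spacetime*, Commun. Math. Phys. 225 (2002) 331.
5. C. J. Fewster, S. Hollands, *Quantum energy inequalities in two-dimensional conformal field theory*, arXiv:math-ph/0412028.
6. H. Bostelmann, D. Cadamuro, C. J. Fewster, *Quantum energy inequality for the massive Ising model*, arXiv:1304.7682.
7. H. Bostelmann, D. Cadamuro, J. Mandrysch, *Quantum energy inequalities in integrable models with several particle species and bound states*, arXiv:2302.00063.
8. H. Bostelmann, D. Cadamuro, *Negative energy densities in integrable quantum field theories at one-particle level*, arXiv:1502.01714.
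9. M. B. Fröb, D. Cadamuro, *A quantum energy inequality in the Sine–Gordon model*, arXiv:2212.07377.
10. H. Bostelmann, C. J. Fewster, *Quantum inequalities from operator product expansions*, arXiv:0812.4760.
11. A. Much, A. G. Passegger, R. Verch, *An approximate local modular quantum energy inequality in general quantum field theory*, arXiv:2210.01145.
12. J. R. Fliss, A. Rolph, *Curious QNEIs from QNEC: new bounds on null energy in quantum field theory*, arXiv:2510.26247.
13. D. Cadamuro, *Energy inequalities in interacting quantum field theories*, arXiv:1912.11102.
14. J. Glimm, A. Jaffe, *A $\lambda\phi^4$ quantum field theory without cutoffs. I*, Phys. Rev. 176 (1968) 1945.
15. L. Rosen, *The $(\phi^{2n})_2$ quantum field theory: higher order estimates*, Comm. Pure Appl. Math. 24 (1971) 417.
16. C. S. Morawetz, *Time decay for the nonlinear Klein–Gordon equation*, Proc. Roy. Soc. A 306 (1968) 291.
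17. R. R. Coifman, D. L. Donoho, *Translation-invariant de-noising*, in *Wavelets and Statistics*, Springer, 1995.
18. E. Nelson, *A quartic interaction in two dimensions*, in *Mathematical Theory of Elementary Particles*, MIT Press, 1966.
19. N. Barashkov, M. Gubinelli, *A variational method for $\Phi^4_3$*, Duke Math. J. 169 (2020) 3339.
20. J. Dereziński, C. Gérard, *Spectral and scattering theory of spatially cut-off $P(\varphi)_2$ Hamiltonians*, Commun. Math. Phys. 213 (2000) 39.
21. I. Daubechies, *Orthonormal bases of compactly supported wavelets*, Comm. Pure Appl. Math. 41 (1988) 909.
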